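\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
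\newcommand{\ad}{\mathrm{ad}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rhobar}{\bar\rho}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lm}{lm}

\title[Modularity in the residually reducible case]{Modularity of residually reducible representations over all totally real fields and at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fontaine--Mazur conjecture}
\subjclass[2010]{11F80, 11F33}

\begin{document}

\begin{abstract}
Let $F$ be any totally real field, $p$ any prime, and $\rho:G_F\to\GL_2(\overline\Q_p)$ an irreducible, odd, geometric representation with distinct Hodge--Tate weights. We prove that $\rho$ is modular if its residual representation is reducible. There is no further condition at $p$ or on the residual characters, and $p=2$ is allowed. The proof also applies when the residual representation is irreducible and modular, and it follows that every such $\rho$ is potentially modular. We show that, after a solvable base change, $\rho$ occurs in the completed cohomology of Hilbert modular varieties, and we conclude by Jiang's classicality theorem. The main new ingredient is a connectedness theorem for pseudo-deformation spaces which needs no bound on Selmer groups.
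\end{abstract}

\maketitle
\tableofcontents

%======================================================================
\section{Introduction}

\subsection{The residually reducible case}
Let $F$ be a totally real field and $p$ a prime. According to Fontaine and Mazur, every irreducible two-dimensional $p$-adic representation $\rho$ of $G_F$ which is odd, geometric and of regular weight should come from a Hilbert cusp form. We study the case where the reduction of $\rho$ is a sum $\bar\chi_1\oplus\bar\chi_2$ of characters. Put $\bar\chi=\bar\chi_1\bar\chi_2^{-1}$.

Skinner and Wiles \cite{SW99} treated ordinary representations, and Pan \cite{Pan22} and Zhang \cite{Zha25} those which are irreducible at every place above $p$. Dieulefait \cite{Die26} allowed both behaviours to occur, provided that $\rho$ is non-split wherever it is reducible. His theorem assumes that $p$ is odd and totally split in $F$, that $F$ is abelian over $\Q$, and that $\bar\chi$ extends to $G_\Q$ and is nontrivial at every place above $p$.

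Over a general $F$, Dotto and Thorne \cite{DT26} prove modularity when $p$ is odd, $\rho$ is ordinary with inverse cyclotomic determinant, and $\bar\chi|_{G_{F(\zeta_p)}}\ne1$. Thorne \cite{Tho26} proves potential modularity, for every $p$, of ordinary potentially crystalline representations of weight two. The case $F=\Q$, $p=2$ is the subject of \cite{OAI26}. Here we remove all of these hypotheses.

\subsection{Setting}
Throughout, $F$ is a totally real field of degree $d$ and $p$ is an arbitrary prime. For a continuous representation $\rho:G_F\to\GL_2(\overline\Q_p)$ we consider the following condition.
\begin{itemize}
\item[(G)] $\rho$ is irreducible, totally odd, unramified at almost all places, and de Rham at the places above $p$, with distinct Hodge--Tate weights for each embedding $F\to\overline\Q_p$.
\end{itemize}
We write $\rhobar$ for the semisimplified reduction. We call $\rho$ (resp.\ $\rhobar$) \emph{modular} if it is isomorphic to the representation $r_\pi$ (resp.\ $\bar r_\pi$) attached to a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_2(\mathbb A_F)$.

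\subsection{The main theorem}

\begin{maintheorem}\label{thm:A}
Assume that $\rho$ satisfies \textup{(G)}. If $\rhobar$ is reducible, then $\rho$ is modular. The same conclusion holds if $\rhobar$ is irreducible and modular.
\end{maintheorem}

In particular the mixed case of \cite{Die26} is settled, including the representations which split at some places above $p$. The second assertion needs no extra work and makes no assumption on the image of $\rhobar$. Special cases of it are known; see \cite[Theorem~1.2]{Jia26b}, and the theorem for odd $p$ and adequate image quoted in \cite[\S6]{LBC}.

The deepest external input is the classicality theorem from the recent preprints of Jiang \cite{Jia26a,Jia26b}, stated below as Theorem~\ref{thm:jiang}. Our contribution is to verify its hypothesis, namely that $\rho$ has a nonzero eigenspace in completed cohomology. That part of the argument (Theorem~\ref{thm:promod} and Proposition~\ref{prop:hilbert}) does not use the de Rham condition.

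\subsection{Two applications of Theorem~\ref{thm:A}}

\begin{maintheorem}\label{thm:B}
Let $A/F$ be an abelian variety of $\GL_2$-type. If $\rhobar_{A,\lambda}$ is reducible for some prime $\lambda$ of its coefficient field, then $A$ is modular.
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
Every $\rho$ satisfying \textup{(G)} becomes modular over a finite totally real Galois extension of $F$.
\end{maintheorem}

We do not prove modularity over $F$ itself when $\rhobar$ is irreducible and not known to be modular.

\subsection{Strategy}
As in \cite{SW99,Pan22,Zha25}, we patch at one-dimensional primes of characteristic $p$, and pass from one irreducible component of a deformation space to the next.

\medskip\noindent\textbf{Connectedness.} The abelian hypotheses in those papers serve to bound Selmer groups, so that the reducible locus cannot disconnect a deformation space. We prove instead that the pseudo-deformation space is always highly connected (Proposition~\ref{prop:conn}). It is the quotient by a reductive group of the zero locus of an equivariant map. The Euler characteristic formula puts the weights of the Koszul complex in the range where local cohomology can be controlled. The tools are Hartshorne's connectedness argument \cite{Hts62} and weight estimates of the kind used for modules of covariants \cite{VdB91} and in \cite{HL15}.

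\medskip\noindent\textbf{Finiteness.} Pa\v sk\=unas' theory, which requires $F_v=\Q_p$, is replaced by the fact that the coinvariants of completed homology under a ramified torus are finite over the Hecke algebra (Proposition~\ref{prop:finite}). The relation between Casimir and Sen operators that we use comes from \cite{DPS25}. The idea of exploiting symbols of the Casimir operator is due to Sorgdrager \cite{Sor26}, and ramified tori appear in this context in the work of Zhao and Hu \cite{ZH26}; see also \cite{DLLM26}. We prove in full the version for families that we need.

\medskip\noindent\textbf{Patching.} We combine Taylor's Ihara avoidance \cite{Tay08}, Scholze's use of ultrafilters \cite{Sch18}, and the twisting method and auxiliary places introduced by Khare and Wintenberger for $p=2$ \cite{KW09}.

\subsection{Organisation}
Section~\ref{sec:local} contains the local results. Section~\ref{sec:ps} proves the connectedness theorem, and Section~\ref{sec:aut} proves pro-modularity for a definite quaternion algebra. In Section~\ref{sec:class} we pass to Hilbert modular varieties and prove Theorem~\ref{thm:A}. The applications are in Section~\ref{sec:app}.

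\subsection*{Notation}
The field $E$ is a sufficiently large finite extension of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We normalize $\mathrm{val}(p)=1$. The cyclotomic character is $\varepsilon$. The sets of places above $p$ and $\infty$ are $\Sigma_p$ and $\Sigma_\infty$, and $G_{F,\Sigma}$ allows ramification at $\Sigma\cup\Sigma_\infty$. For $v\nmid p\infty$, $q_v$ is the order of the residue field, $\phi_v\in G_v$ is a geometric Frobenius element, and $\tau_v$ lifts a generator of the maximal pro-$p$ quotient of inertia. We normalize $r_\pi$ so that $T_v$ acts by $\tr r_\pi(\phi_v)$ and the central character corresponds to $\varepsilon\det r_\pi$. Pseudo-representations are determinants in the sense of \cite{Che14}. We write $h^i=\dim H^i$. The dimension of a finite module is that of its support.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For a complete Noetherian local ring $B$, put $B^\natural=\varprojlim_k\prod_{\mathcal U}B/\m_B^k$. This ring is obtained from $B$ by extending the residue field to its ultrapower, which is a separable extension. Thus $B\to B^\natural$ is faithfully flat and regular, and $\dim B^\natural=\dim B$.

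%======================================================================
\section{Local preliminaries}\label{sec:local}

\subsection{Local lifting rings}\label{sec:rings}
Let $\rhobar:G_F\to\GL_2(\F)$ have determinant $\bar\varepsilon^{-1}$. Let $S$ be a finite set of places $v\nmid p\infty$ at which $q_v\equiv1\bmod p^2$ and $\rhobar|_{G_v}$ is trivial. Fix a root of unity $\zeta_0$ of order $p^2$, and let $\zeta\in\{1,\zeta_0\}$. Let $R_v$ classify the lifts of $\rhobar|_{G_v}$ with the following property.
\begin{itemize}
\item For $v\mid p$: the determinant is $\varepsilon^{-1}$.
\item For $v\mid\infty$: complex conjugation has trace $0$ and determinant $-1$.
\item For $v\in S$: $\tau_v$ has trace $\zeta+\zeta^{-1}$ and determinant $1$. The determinant of $\phi_v$ is free.
\end{itemize}
Let $R^\loc_\zeta$ be their completed tensor product. Modulo $\varpi$ it does not depend on $\zeta$.

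\begin{lemma}\label{lem:local}
The ring $R_\zeta^\loc$ has dimension $1+5d+3|\Sigma_p|+4|S|$. Let $B$ be obtained from it by successively adjoining formal variables, completing at primes containing $\varpi$, and applying $\natural$. Assume that $\phi_v$ acts unipotently over the residue field of $B$ for all $v\in S$. Then $B$ is equidimensional and its generic points have characteristic $0$. Moreover:
\begin{enumerate}
\item if $\zeta=\zeta_0$, then $\Spec B$ is irreducible;
\item if $\zeta=1$, then each prime minimal over $\varpi B$ contains a unique minimal prime of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\mid p$, the ring $R_v$ is an $\cO$-flat complete intersection of relative dimension $3+3[F_v:\Q_p]$ with normal special fibre \cite[Corollary~5.4 and Theorem~5.6]{BIP23}. For $v\mid\infty$ it is a completed local ring of the surface $x^2+yz=1$, and has the same properties in relative dimension $2$. These properties pass to completed tensor products, by Serre's criterion and the Jacobian criterion.

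For $v\in S$, the ring $R_v$ is a completed local ring of
\[
X_v=\{(\Phi,\Theta)\in\GL_2\times\SL_2:\ \tr\Theta=\zeta+\zeta^{-1},\ \Phi^{-1}\Theta\Phi=\Theta^{q_v}\}.
\]
Put $X=\prod_{v\in S}X_v$. All our rings are excellent, so the operations in the statement are regular morphisms and preserve equidimensionality. Hence $\Spec B\to X$ is flat with geometrically normal fibres. We shall see that every component of $X_v$ is flat of relative dimension $4$, which gives the first assertions.

(1) Let $\widetilde X_v$ classify the commuting pairs $(\Phi,\Theta)\in\GL_2\times\SL_2$ together with a stable line on which $\Theta$ acts by $\zeta$. Locally on the space of lines, $\Phi=\left(\begin{smallmatrix}a&x\\0&a'\end{smallmatrix}\right)$ and $\Theta=\left(\begin{smallmatrix}\zeta&y\\0&\zeta^{-1}\end{smallmatrix}\right)$, with the single equation $(a-a')y=(\zeta-\zeta^{-1})x$. So $\widetilde X=\prod\widetilde X_v$ is flat, with smooth generic fibre and reduced special fibre. It is therefore normal.

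We have $\Theta^{p^2}=1$ on $\widetilde X_v$ and at every geometric point of $X_v$. This gives a proper surjection $\widetilde X\to X$, bijective on geometric points of characteristic $0$. Two commuting unipotent matrices have either one common stable line or a $\mathbf P^1$ of them. Hence $\widetilde X\times_X\Spec B$ has connected closed fibre. It is connected and normal, so it is irreducible, and it surjects onto $\Spec B$.

(2) The open set $\Theta\ne1$ is smooth of relative dimension $4$: it is a torsor under the centralizer over the regular unipotent class. On the open set where the eigenvalues of $\Phi$ do not have ratio $q_v^{\pm1}$, the reduced subscheme is given by $\Theta=1$, and is again smooth of relative dimension $4$. The union of these two sets is dense in both fibres. A prime minimal over $\varpi B$ lies over a generic point of the special fibre of $X$. So $B_{\mathrm{red}}$ is normal at this prime.
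\end{proof}

\subsection{Casimir operators and a ramified torus}\label{sec:casimir}
For $v\mid p$, let $\pi_v$ be a uniformizer of $F_v$ and $e_v$ the ramification index. Consider the basis
\[
h=\begin{pmatrix}0&\pi_v\\1&0\end{pmatrix},\qquad y=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad z=\begin{pmatrix}0&\pi_v\\-1&0\end{pmatrix}
\]
of $\mathfrak{sl}_2(F_v)$. Put $\mathfrak k=\bigoplus_{v\mid p}p^3\cO_{F_v}\langle h,y,z\rangle$ and $\mathfrak h=\bigoplus_{v\mid p}p^3\cO_{F_v}h$. Then $[\mathfrak k,\mathfrak k]\subset p^3\mathfrak k$. The group $K=\exp\mathfrak k$ is a uniform open subgroup of $\PGL_2(F\otimes\Q_p)$, and $H=\exp\mathfrak h\simeq\Z_p^d$. Let $\Lambda=\cO[[K]]$, and let $\cD$ be the algebra of $E$-valued locally $\Q_p$-analytic distributions on $K$. It is flat over $\Lambda$ \cite[Theorem~5.2]{ST03}.

For an embedding $\sigma:F_v\to E$, let $h_\sigma,y_\sigma,z_\sigma\in\mathfrak k\otimes E\subset\cD$ be the $\sigma$-components of $h,y,z$. The Casimir element
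\[
C_\sigma=y_\sigma^2+\sigma(\pi_v)^{-1}(h_\sigma^2-z_\sigma^2)
\]
acts by $k_\sigma(k_\sigma+2)$ on $W_k=\bigotimes_\sigma\mathrm{Sym}^{k_\sigma}\otimes\det^{-k_\sigma/2}$, where $k_\sigma\in2\Z_{\ge0}$. The map $\cD\to\prod_k\End(W_k)$ is injective, because polynomial functions are dense in the locally analytic functions on $K$ by Amice's theorem.

Choose lifts $\lambda_j\in\cO_{F_v}$ of an $\F_p$-basis of the residue field. The elements $p^3\lambda_j\pi_v^lu$, for $v\mid p$, $0\le l<e_v$ and $u\in\{h,y,z\}$, form a $\Z_p$-basis $x_1,\dots,x_{3d}$ of $\mathfrak k$. Put
\[
b_i=\exp(x_i)-1,\qquad \mu_i=\begin{cases}l/e_v&\text{if }u=y,\\(l+\frac12)/e_v&\text{if }u=h,z,\end{cases}\qquad \omega_i=p^{\mu_i}\in[1,p).
\]
Let $P=\cO[[t_1,\dots,t_a]]$ and $\Omega=P\widehat\otimes_\cO\Lambda$. Every element of $\Omega$ is uniquely a sum of ordered monomials $\varpi^jt^\beta b^\alpha$ with Teichm\"uller coefficients. Given $\eta>0$ and $0<s<1/(2p)$, give this monomial the weight
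\[
j\,\mathrm{val}(\varpi)+\eta|\beta|+s\,\omega\cdot\alpha .
\]
Let $w(f)$ be the least weight occurring in $f$. Let $\ini_w(f)\in\F[\Pi,t,X]$ be the sum of the terms of that weight, with $\Pi,X_i$ in place of $\varpi,b_i$.

Then $w$ is multiplicative, and its graded ring is the commutative polynomial ring $\F[\Pi,t,X]$. Indeed, commutators in $K$ are $p^3$-th powers, so $b_ib_j-b_jb_i$ is a sum of words of weight at least $\min(1,p^3s)>s(\omega_i+\omega_j)$. Reordering a word therefore changes it only by words of larger weight. The function $w$ extends by continuity to $\cD$.

\begin{lemma}\label{lem:symbol}
Let $s_0,c>0$. Consider the pairs $(\sigma,s)$ with $s<s_0$ and $w(C_\sigma)<-c$. The corresponding polynomials $\ini_w(C_\sigma)|_{\Pi=1}$, together with the $X_i$ for $x_i\in\mathfrak h$, generate an ideal of finite codimension in $\F[X]$.
\end{lemma}

\begin{proof}
Fix $v$ and write $e=e_v$. Let $(\theta_{jl})$ be the basis of $F_v$ dual to $(\lambda_j\pi_v^l)$ under the trace. Then
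\[
u_\sigma=p^{-3}\sum_{j,l}\sigma(\theta_{jl})\log(1+b_{jlu})\qquad(u=h,y,z).
\]
The basis $(\lambda_j\pi_v^l)$ is adapted to the chain of lattices $\pi_v^n\cO_{F_v}$, so its dual is adapted to the dual chain. Hence there is $\gamma\in F_v^\times$ such that, for each $l$, the $\gamma\pi_v^l\theta_{jl}$ are units whose residues $\vartheta_{jl}$ form a basis of the residue field.

In $\log(1+b_i)$, only the terms $\pm b_i^{p^n}/p^n$ can have least weight. Put $\varphi(\mu)=sp^\mu-\mu$. Up to an additive constant depending only on $v$, the corresponding term of $u_\sigma$ has weight $\varphi(\mu_i+n)$ if $u=y$, and $\varphi(\mu_i+n)+\frac1{2e}$ if $u=h,z$. The factor $\sigma(\pi_v)^{-1}$ in $C_\sigma$ compensates for this shift.

Now fix $l$ and $u\in\{y,z\}$, let $\mu$ be the corresponding $\mu_i$, and take $s=p^{-\mu-n}/\log p$ with $n$ large. The strictly convex function $\varphi$ has its minimum at $\mu+n$, and this minimum tends to $-\infty$ with $n$. Put $L_u=\sum_j\bar\sigma(\vartheta_{jl})X_{jlu}^{p^n}$. Up to a nonzero scalar, $\ini_w(C_\sigma)|_{\Pi=1}$ is $L_y^2$ if $u=y$, and $L_h^2-L_z^2$ if $u=z$. The matrix $(\bar\sigma(\vartheta_{jl}))_{\bar\sigma,j}$ is invertible. So every $X_{jlu}$ lies in the radical of our ideal.
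\end{proof}

\subsection{A finiteness theorem}
Suppose given, for each $\sigma$, a series $\nu_\sigma\in E[[t_1,\dots,t_a]]$ converging on the open unit polydisc. Let $N$ be a finitely generated left $\Lambda$-module with a commuting continuous action of $P$. We call $N$ \emph{classical} if there is a $\Lambda$-linear injection $N\to\Lambda^{m}$ with the following property. For every $k$, the action of $P$ descends to the image of $N[1/p]$ in $\End(W_k)^m$, it is semisimple there, and its eigensystems satisfy $\nu_\sigma=k_\sigma(k_\sigma+2)$ for all $\sigma$. A $P$-stable submodule of a classical module is classical.

\begin{proposition}\label{prop:finite}
If $N\ne0$ is classical, then the module of coinvariants $N_H$ is finite over $P$, of dimension at least $2d+1$.
\end{proposition}

\begin{proof}
Choose a surjection $\Lambda^l\to N$, and let $e_1,\dots,e_l$ be the standard basis. Let $I_0$ be the kernel, and let $I$ be the kernel of the extension $\Omega^l\to N$. Choose $n_0$ with $\m_P^{n_0}N\subset\m_\Lambda N$.

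\emph{Step 1: for all $\eta$ and $s$, the element $(C_\sigma-\nu_\sigma)e_i$ is a $w$-adic limit of elements of $I[1/p]$.}
Write $\nu_\sigma=\sum\nu_\beta t^\beta$. Choose $\gamma_\beta\in\m_\Lambda^{\lfloor|\beta|/n_0\rfloor}\Lambda^l$ with $t^\beta e_i-\gamma_\beta\in I$. The series $\gamma=\sum\nu_\beta\gamma_\beta$ converges in $\cD^l$. By hypothesis, $C_\sigma e_i-\gamma$ maps to zero in every $\End(W_k)^m$, hence in $\cD^m$. By flatness it lies in $\cD I_0$, in which $I_0[1/p]$ is dense. It remains to note that
\[
(C_\sigma-\nu_\sigma)e_i=(C_\sigma e_i-\gamma)-\sum\nu_\beta(t^\beta e_i-\gamma_\beta).
\]

\emph{Step 2: a standard basis independent of $s$.}
For $0\ne f\in\Omega^l$, let $\ini(f)\in\F[\Pi,t,X]^l$ be the sum of the terms for which $(j,|\beta|,\omega\cdot\alpha)$ is lexicographically least. Let $\lm(f)$ be the leading monomial of $\ini(f)$ for a fixed monomial order. By Dickson's lemma there are $f_1,\dots,f_n\in I$ such that $\lm(f)$ is divisible by some $\lm(f_i)$ whenever $0\ne f\in I$. As $N$ is $\cO$-flat, we may assume that $\varpi\nmid f_i$. We can then fix $\eta$ and $s_0$ such that $\ini_w(f_i)=\ini(f_i)$ for all $i$ and all $s<s_0$.

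For such $s$, divide an element $f\in I$ by the $f_i$, one weight at a time. This gives $f=\sum a_if_i+f'$, where no monomial of $f'$ is divisible by any $\lm(f_i)$. Since $f'\in I$, we get $f'=0$. Thus $\ini_w(f)$ lies in the submodule $J$ generated by the $\ini(f_i)$, which does not depend on $s$.

\emph{Step 3: finiteness.}
Let $\bar J\subset\F[X]^l$ be the image of $J$ under $\Pi\mapsto1$, $t\mapsto0$. It is generated by those $\ini(f_i)$ which do not involve $t$, and these are initial forms of relations in $N/\m_PN$. So the graded module of $N_H/\m_PN_H$ is a quotient of
\[
\F[X]^l\big/\big(\bar J+(X_i:x_i\in\mathfrak h)\F[X]^l\big).
\]
The number $w(\nu_\sigma)$ depends only on $\eta$. If $s<s_0$ and $w(C_\sigma)<w(\nu_\sigma)$, then Steps 1 and 2 show that $\ini_w(C_\sigma)|_{\Pi=1}\,e_i\in\bar J$ for all $i$. By Lemma~\ref{lem:symbol}, $N_H/\m_PN_H$ is finite. Since $N_H$ is compact, it is finite over $P$.

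\emph{Step 4: dimension.}
By Step 3, $N$ is finite over $P[[H]]$, and $\m_{P[[H]]}^{n_0j}N\subset\m_\Lambda^jN$ for all $j$. The module $N$ surjects onto a nonzero left ideal of $\Lambda$, and $\mathrm{gr}_{\m_\Lambda}\Lambda$ is a polynomial ring in $3d+1$ variables. Hence the length of $N/\m_\Lambda^jN$ grows at least like $j^{3d+1}$. So $N$ has dimension at least $3d+1$ over $P[[H]]$, and $\dim N_H\ge2d+1$.
\end{proof}

%======================================================================
\section{Pseudo-deformation spaces}\label{sec:ps}

From here to Section~\ref{sec:transfer}, $\rhobar$ and $S$ are as in Section~\ref{sec:rings}. We put $\Sigma=\Sigma_p\cup S$ and assume:
\begin{itemize}
\item[(H1)] $d$ is even and $d\ge2|S|+2$.
\item[(H2)] $\rhobar$ factors through $G_{F,\Sigma}$, and it is absolutely irreducible or a sum of two characters. In the second case it is trivial if $p=2$.
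\end{itemize}
For a finite set $Q$ of finite places outside $\Sigma$, let $R_Q$ classify the pseudo-deformations of $\rhobar$ on $G_{F,\Sigma\cup Q}$ with determinant $\varepsilon^{-1}$ and with trace zero on all complex conjugations. Let $R_{\zeta,Q}$ be its quotient by the elements $\tr\tau_v-\zeta-\zeta^{-1}$, $v\in S$. We omit $Q$ when it is empty, and we put $\bar R=R_1/\varpi=R_{\zeta_0}/\varpi$.

\subsection{Equivariant presentations}
For a representation $\bA$ of a reductive group $G$ over $\F$, put $\cP=\F[\bA]$. Let $\n$ be the irrelevant ideal of $\cP^G$, let $\widehat P$ be the $\n$-adic completion of $\cP^G$, and put $\widehat\cP=\cP\otimes_{\cP^G}\widehat P$. We refer to \cite{Jan03} for the cohomology of algebraic groups.

\begin{lemma}\label{lem:dual}
Let $G=\PGL_2$ act on $\bA=\mathfrak{gl}_2^n$ by conjugation. Let $V$ be a finite-dimensional representation with weights in $[2-n,n-2]$, the roots having weights $\pm1$. Then $H^i(G,R\Gamma_\n(\cP)\otimes V^\vee)$ is the graded dual of $H^{4n-3-i}(G,\cP\otimes V)$.
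\end{lemma}

\begin{proof}
Write the coordinates as $\left(\begin{smallmatrix}a_i&b_i\\c_i&d_i\end{smallmatrix}\right)$, so that the functions $b_i$ and $c_i$ have weights $-1$ and $1$. The ideal $\n$ cuts out the set $\mathcal N$ of tuples conjugate to strictly upper triangular ones. Let $B\subset G$ be the upper Borel subgroup, so that $R\Gamma(G,-)=R\Gamma(B,-)$ on $G$-modules.

The functions on the unipotent radical of $B$ have weights $\le0$. By the Hochschild complex, a $B$-module with only negative weights therefore has no cohomology. The local cohomology of $\cP$ along $\{c=0\}$ has weights $\le-n$. So does the local cohomology along $\mathcal N\cap\{c=0\}=\{a=c=d=0\}$. We may thus replace $\bA$ by $\bA^\circ=\{c\ne0\}$ when computing $B$-equivariant cohomology, with or without supports in $\mathcal N$, for coefficients of weights at most $n-1$.

The group $B$ acts freely on $\bA^\circ$, with slice $\{c_i=1,\,a_i=0\}$ over $\{c_i\ne0\}$. The quotient $Y$ is smooth of dimension $4n-2$ and affine over $\mathbf P^{n-1}$. The image $Z$ of $\mathcal N\cap\bA^\circ$ is the section $\{a=b=d=0\}$, and dilations contract $Y$ onto $Z$. Let $\mathcal V$ be the bundle on $Y$ defined by $V$. The first group in the statement is $H^i_Z(Y,\mathcal V^\vee)$. By Serre duality this is the graded dual of $H^{4n-2-i}(Y,\mathcal V\otimes\omega_Y)$.

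Both $\omega_Y$ and $\omega_{G/B}$ are defined by the character $\lambda=\det\mathrm{Lie}\,B$, of weight $1$. Since $R\Gamma(G/B,\omega_{G/B})=\F[-1]$, we obtain
\[
R\Gamma(Y,\mathcal V\otimes\omega_Y)=R\Gamma(B,\cP\otimes V\otimes\lambda)=R\Gamma(G,\cP\otimes V)[-1].\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pres}
There are a reductive group $G$, representations $\bA$ and $\bV$ of $G$, and an element $f\in(\widehat\cP\otimes\bV)^G$ vanishing at the origin, with the following properties. The image of $\{f=0\}$ in $\Spec\widehat P$ is homeomorphic to $\Spec R/\varpi$, and
\begin{equation}\label{eq:van}
H^i\big(G,R\Gamma_\n(\cP)\otimes\textstyle\bigwedge^k\bV^\vee\big)=0\qquad\text{whenever }i-k<2d.
\end{equation}
\end{lemma}

\begin{proof}
We use Tate's Euler characteristic formula, and the surjectivity of $H^2(G_{F,\Sigma},-)\to\bigoplus_{v\mid\infty}H^2(G_v,-)$, which follows from Poitou--Tate duality.

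\emph{Case 1: $\rhobar$ is absolutely irreducible.}
By obstruction theory \cite{Boc07}, the global lifting ring with fixed determinant has a presentation over the completed tensor product of the fixed-determinant lifting rings at the infinite places. The number of variables minus the number of relations is
\[
(\dim Z^1-h^2)(G_{F,\Sigma},\ad^0\rhobar)-\sum_{v\mid\infty}(\dim Z^1-h^2)(G_v,\ad^0\rhobar)=3 .
\]
Base change to the complete intersection $\widehat\bigotimes_{v\mid\infty}R_v$, of relative dimension $2d$, and set the three framing variables to zero. This presents $R/\varpi$ with $2d$ more variables than relations. We take $G=1$.

\emph{Case 2: $\rhobar$ is reducible and $p$ is odd.}
Let $G=\mathbb G_m$ act by diagonal conjugation on $\bA=H^1(G_{F,\Sigma},\ad^0\rhobar)$ and $\bV=H^2(G_{F,\Sigma},\ad^0\rhobar)$. Let $\mathcal R$ classify the lifts to $\F$-algebras with determinant $\varepsilon^{-1}$ on which a fixed complex conjugation is diagonal. The group $G$ grades the quotients $\mathcal R/\m_{\mathcal R}^j$, and the tangent space is $\bA$. So $\mathcal R=\F[[\bA]]/J$ with $J$ homogeneous. The usual injection $(J/\m J)^\vee\to\bV$ is equivariant, since the obstruction can be computed from a set-theoretic lift with homogeneous entries. Homogeneous generators of $J$ thus give $f$ (compare \cite{WE20}).

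The ring $\mathcal R^G$ is generated by traces. Every one-dimensional prime of $R/\varpi$ comes from a point of $\mathcal R$, as one sees by choosing a lattice with split reduction over a ramified extension. Hence $R/\varpi\to\mathcal R^G$ is surjective with nilpotent kernel.

Write $\cP=\F[a,b,c]$, with $n_0,n_-,n_+$ variables of weights $0,-1,1$ respectively. Since $\bar\chi$ is totally odd, the corresponding weight spaces of $\bV^\vee$ have dimensions $n_0-1$, $n_--d$ and $n_+-d$. So the weights of $\bigwedge^k\bV^\vee$ lie in $[d-n_-,n_+-d]$. The zero locus of $\n$ is $\{a=b=0\}\cup\{a=c=0\}$. Local cohomology along the first subspace has weights $\ge n_-$, and along the second it has weights $\le-n_+$. Neither contributes to the invariants. By Mayer--Vietoris, the group in \eqref{eq:van} vanishes for $i<\dim\bA-1=\dim\bV+2d$, which suffices.

\emph{Case 3: $p=2$ and $\rhobar$ is trivial.}
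Pseudo-deformations factor through the maximal pro-$2$ quotient $\Gamma$ of $G_{F,\Sigma}$. Choose generators $g_1,\dots,g_n$ of $\Gamma$, of which the first $d$ are complex conjugations, one for each infinite place. Let $\Gamma'$ be the pro-$2$ group on these generators with the relations $g_1^2=\dots=g_d^2=1$.

With coefficients in $\F_2$, the group $H^2(\Gamma)$ injects into $H^2(G_{F,\Sigma})$, which has dimension $h^1(\Gamma)-1$. So the kernel of $H^2(\Gamma)\to H^2(\Gamma')=\bigoplus_{v\mid\infty}H^2(G_v)$ has dimension at most $h^1(\Gamma)-1-d$. By inflation--restriction, $\Gamma$ is the quotient of $\Gamma'$ by $m=n-d-1$ relations $w_j$.

Take $G=\PGL_2$ and $\bA=\mathfrak{gl}_2^n$, with generic matrices $X_i$. The algebra $(\widehat\cP\otimes\mathfrak{gl}_2)^G$ is finite over $\widehat P$, and $g_i\mapsto1+X_i$ extends continuously to the free pro-$2$ group. This identifies $\widehat P$ with the pseudo-deformation ring of that group modulo $\varpi$, by \cite{Don92} and \cite[Theorem~1.15]{Che14}. Let $f$ consist of
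\begin{itemize}
\item the images of the $w_j$ in $\mathfrak{pgl}_2=\mathfrak{gl}_2/\F$,
\item the functions $\det g_i-1$ for $i\le n$, and the functions $\tr g_i$ for $i\le d$.
\end{itemize}
Over a field of characteristic $2$, a scalar matrix of determinant $1$ is the identity. Pseudo-representations over algebraically closed fields come from representations \cite[Theorem~2.12]{Che14}. Hence $\{f=0\}$ has image $\Spec R/\varpi$.

Here $\bV=\mathfrak{pgl}_2^m\oplus\F^{n+d}$ has dimension $4n-3-2d$, and the weights of $\bigwedge^k\bV$ lie in $[-m,m]$. By Lemma~\ref{lem:dual}, we must show that $H^j(G,\cP\otimes\bigwedge^k\bV)=0$ for $j>\dim\bV-k$. The modules $\cP$, $\mathfrak{gl}_2$ and $\mathfrak{pgl}_2=\mathrm{Sym}^2\otimes\det^{-1}$ have good filtrations. So do their tensor products, which are therefore acyclic. The module $\bigwedge^3\mathfrak{pgl}_2$ is trivial, and $\bigwedge^2\mathfrak{pgl}_2=\mathfrak{sl}_2$ has the resolution $\mathfrak{gl}_2\to\F$. A summand $\bigotimes_i\bigwedge^{k_i}\mathfrak{pgl}_2$ of $\bigwedge^k\bV$ thus contributes only in degrees at most $\#\{i:k_i=2\}\le\dim\bV-k$.
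\end{proof}

\subsection{Connectedness}

\begin{proposition}\label{prop:conn}
Divide the irreducible components of $\Spec\bar R$ into two nonempty sets, with unions $Z_1$ and $Z_2$. Then $\dim(Z_1\cap Z_2)\ge2d-1-|S|$.
\end{proposition}

\begin{proof}
Suppose that $n=\dim(Z_1\cap Z_2)\le2d-2-|S|$. Both $Z_i$ have dimension greater than $n$. View them inside $\Spec\widehat P$, and cut by a system of parameters of $Z_1\cap Z_2$. We obtain closed sets $Z_1',Z_2'$ of positive dimension which meet only at the closed point.

Let $\mathcal K$ be the Koszul complex over $\widehat\cP$ on $f$, on invariant lifts of the $|S|$ equations defining $\bar R$, and on these $n$ parameters. The complex of $\widehat P$-modules $\mathcal L=R\Gamma(G,\mathcal K)$ is supported on $Z_1'\cup Z_2'$. By \eqref{eq:van}, $H^i_\n(\mathcal L)=0$ for $i<2d-|S|-n$, and in particular for $i=1$. The Mayer--Vietoris sequence then shows that
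\[
H^0_{Z_1'}(\mathcal L)\oplus H^0_{Z_2'}(\mathcal L)\longrightarrow H^0(\mathcal L)
\]
is surjective. Apply this to the class of $1$. In the ring $H_0(\mathcal K)^G$ we get $1=e_1+e_2$, with $e_i$ supported on $Z_i'$. Neither $e_i$ is a unit. But $H_0(\mathcal K)^G$ is local, since by geometric reductivity its spectrum is homeomorphic to $Z'_1\cup Z'_2$. This is a contradiction.
\end{proof}

\subsection{Nice primes}
Adapting the terminology of \cite{SW99}, we call a prime $\q$ of $\bar R$ \emph{nice} if $\dim\bar R/\q=1$, if $\tr\phi_v-2\in\q$ for all $v\in S$, and if the semisimple representation at $\q$ has Zariski dense image in $\PGL_2$.

\begin{lemma}\label{lem:nice}
Every closed subset of $\Spec\bar R$ of dimension greater than $d+|S|$ contains a nice prime.
\end{lemma}

\begin{proof}
Let $Z$ be the closed locus where the pseudo-representation becomes reducible on one of the finitely many subgroups of index at most $2$ of $G_{F,\Sigma}$. At a generic point $\mathfrak r$ of $Z$, the representation is either $\psi\oplus\psi^{-1}\varepsilon^{-1}$, or $\Ind_{G_L}^{G_F}\psi$ with $L/F$ quadratic. In the second case the product of $\psi$ and its conjugate is $\varepsilon^{-1}$, which has finite order in characteristic $p$.

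The character $\psi$ takes values in a finite extension of $\bar R/\mathfrak r$, and it determines all traces. By class field theory, up to a character of finite order it factors through a free $\Z_p$-module of rank at most $d$. Indeed, both $(\cO_F\otimes\Z_p)^\times$ and the minus part of $(\cO_L\otimes\Z_p)^\times$ have rank $d$. Hence $\dim Z\le d$.

After imposing the $|S|$ conditions on Frobenius traces, we can therefore choose a one-dimensional prime $\q\notin Z$ in the given set. Its projective image is infinite, since otherwise all traces would be algebraic over $\F_p$ and $\q$ would be maximal. A proper infinite algebraic subgroup of $\PGL_2$ preserves a line or a pair of lines. So the image is dense.
\end{proof}

%======================================================================
\section{Completed cohomology and pro-modularity}\label{sec:aut}

\subsection{Completed cohomology}
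Let $D/F$ be the quaternion algebra ramified exactly at the infinite places, and let $\mathbf G=D^\times/\mathbb G_m$. Let $U_0(Q)$ be the tame level which is Iwahori at $S\cup Q$ and maximal elsewhere, and put $U=U_0(\emptyset)$. For $v\in S\cup Q$, the ratio of the diagonal entries maps the Iwahori subgroup onto the maximal $p$-quotient $\Delta_v$ of $\F_{q_v}^\times$. Let $\delta_v\in\Delta_v$ correspond to $\tau_v$. Put $\Delta_Q=\prod_{v\in Q}\Delta_v$ and $U_1(Q)=\ker(U_0(Q)\to\Delta_Q)$.

Consider the continuous $\cO$-valued functions on $\mathbf G(F)\backslash\mathbf G(\mathbb A_F^\infty)$ on which $U_1(Q)$ acts through the character $\delta_v\mapsto\zeta$, $v\in S$. Let $M_{\zeta,Q}$ be the $\cO$-dual of this space. Arithmetic stabilizers are finite and $K$ is torsion-free, so $M_{\zeta,Q}$ is finite free over $\Lambda[\Delta_Q]$. Its reduction modulo $\varpi$ does not depend on $\zeta$. It embeds in $\prod_k\End(W_k)\otimes_\Lambda M_{\zeta,Q}$, whose factors are sums of duals of spaces of classical forms of weight $W_k$. Identities between Hecke operators can therefore be checked on classical forms.

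Let $\T_{\zeta,Q}\subset\End_\Lambda(M_{\zeta,Q})$ be the closed subalgebra generated by the $T_v$, $v\notin\Sigma\cup Q$. It is a finite product of local rings. Let $\m$ be the ideal defined by $\rhobar$. We use local--global compatibility for Hilbert modular forms, including at $p$ (see \cite{Ski09}); a one-dimensional automorphic representation $\eta\circ\mathrm{Nrd}$ corresponds to $\eta\oplus\eta\varepsilon^{-1}$. Gluing the resulting pseudo-representations gives a surjection $R_{\zeta,Q}\to(\T_{\zeta,Q})_\m$. Under this map $\tr\tau_v$ acts by $\delta_v+\delta_v^{-1}$ for $v\in Q$.

For each $\sigma$, the discriminant of the $\sigma$-component of the Sen polynomial is an analytic function on the generic fibre of $R_Q$ \cite{DPS25,PQ25}. At a classical point of weight $W_k$ its value is $(k_\sigma+1)^2$. Choose a surjection $P\to R_Q$, and let $\nu_\sigma+1$ be a lift of this function to the open polydisc. Then $(M_{\zeta,Q})_\m$ is classical in the sense of Section~\ref{sec:local}. Put
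\[
\cM_{\zeta,Q}=\big((M_{\zeta,Q})_\m\big)_H .
\]
We write $M$, $\T$ and $\cM$ when $\zeta=1$ and $Q=\emptyset$.

\begin{lemma}\label{lem:modules}
\begin{enumerate}
\item $\cM_{\zeta,Q}$ is finite over $R_{\zeta,Q}$ and flat over $\cO[\Delta_Q]$. If $M_\m\ne0$, then $\dim\cM\ge2d+1$.
\item Let $\q$ be a prime of $\bar R$ which contains no $f_v=(q_v+1)^2-(\tr\phi_v)^2$ with $v\in Q$. Then $(\cM_{\zeta,Q})_{\Delta_Q}$ and $\cM_\zeta^{\oplus2^{|Q|}}$ become isomorphic after localizing at $\q$.
\item Let $p=2$, and let $\mu$ be a quadratic character which is unramified outside $Q$ and trivial at $\Sigma_p\cup\Sigma_\infty$. Then $\cM_{\zeta,Q}$ has an automorphism which is semilinear for the automorphism of $R_{\zeta,Q}$ given by twisting by $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module is a direct summand of a product of copies of $\cO[\Delta_Q]$, hence flat. The rest is Proposition~\ref{prop:finite}.

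(2) The coinvariants are the module of level $U_0(Q)$, and we add one place $v$ at a time. Let $\iota$ be the degeneracy map from two copies of the module of lower level, and let $\iota'$ be the map in the other direction. Then $\iota'\iota=\left(\begin{smallmatrix}q_v+1&T_v\\T_v&q_v+1\end{smallmatrix}\right)$ has determinant $f_v$. Forms which are new at $v$ are killed by $f_v$. So the identity $f_v\,(f_v-\iota\,\mathrm{adj}(\iota'\iota)\,\iota')=0$ holds on classical forms, and hence everywhere. Thus $\iota$ becomes an isomorphism when $f_v$ is inverted.

(3) Multiply functions by $\mu\circ\mathrm{Nrd}$, which is trivial on the centre, on $U_1(Q)$ and on $K$.
\end{proof}

\subsection{Taylor--Wiles places}
Let $\q$ be a nice prime. After an unramified extension of $E$, it is defined by a lift $\rho_\q:G_{F,\Sigma}\to\GL_2(\F[[T]])$ of $\rhobar$, where $\F[[T]]$ is finite over $\bar R/\q$. Put $\Bbbk=\F((T))$, and let $\ad$ be the four-dimensional adjoint representation over $\Bbbk$. Put $\epsilon=1$ if $p=2$, and $\epsilon=0$ otherwise.

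\begin{lemma}\label{lem:TW}
There is an integer $r$ such that, for every large $N$, there is a set $Q_N$ of $r$ finite places outside $\Sigma$ with the following properties.
\begin{enumerate}
\item For $v\in Q_N$, we have $q_v\equiv1\bmod p^N$, and $\rho_\q(\phi_v)$ has distinct eigenvalues.
\item The kernel of $H^1(G_{F,\Sigma},\ad(1))\to\bigoplus_{v\in Q_N}H^1(G_v,\ad(1))$ has dimension $2\epsilon$.
\item Let $\Gamma_N$ be the Galois group of the maximal abelian extension of $F$ of exponent $p^N$ which is unramified outside $Q_N$ and split at $\Sigma_p\cup\Sigma_\infty$. Then $\Gamma_N\simeq(\Z/p^N)^t$, where $t=r+1+\epsilon-d-|\Sigma_p|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p$ odd, let $F_N=F(\mu_{p^N})$. Then $H^1(F_N/F,\Bbbk(1))=0$, since complex conjugation is central and acts by $-1$.

For $p=2$ we follow \cite{KW09}. Let $\xi$ be a root of unity of maximal $2$-power order with $\xi+\xi^{-1}\in F$, and put $\alpha=2+\xi+\xi^{-1}$. This is a totally positive nonsquare and a unit outside $2$, and $\sqrt\alpha\in F(\mu_{2^N})$ for large $N$. Let $F_N=F(\mu_{2^{N+1}},\alpha^{1/2^N})$. The quartic field $F(\alpha^{1/4})$ has a real place, so it is not Galois over $F$. As $F_N$ is cyclic over $F(\mu_{2^{N+1}})$, the latter is the maximal abelian subextension of $F_N/F$. Thus $H^1(F_N/F,\Bbbk(1))$ has dimension $2$.

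In both cases, the kernel of restriction from $H^1(G_{F,\Sigma},\ad(1))$ to $G_{F_N}$ has dimension $2\epsilon$. Let $\kappa$ be a cocycle whose class is not in this kernel. It defines a nontrivial first-order deformation of the absolutely irreducible representation $\rho_\q|_{G_{F_N}}$. Such deformations are detected by traces \cite{Car94}, so $\tr(\kappa(g)\rho_\q(g))\ne0$ on a nonempty open subset of $G_{F_N}$. By Zariski density, this subset contains an element $g$ for which $\rho_\q(g)$ has distinct eigenvalues. The nonvanishing of the trace implies that $\kappa(g)\notin(g-1)\ad$. Chebotarev's theorem now gives a place which splits in $F_N$, satisfies (1), and detects $\kappa$. Repeating this, we obtain (1) and (2) with $r=h^1(G_{F,\Sigma},\ad(1))+d+|\Sigma_p|$ and with all places split in $F_N$.

For $n\le N$, let $V_n\subset H^1(G_{F,\Sigma_p},\mu_{p^n})$ consist of the classes trivial at $Q_N$. The Greenberg--Wiles formula gives
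\[
\#(\Gamma_N/p^n)=\#V_n\cdot p^{-\epsilon}\cdot p^{n(t-\epsilon)}.
\]
Since $(\ad/\Bbbk)(1)$ has no invariants, $V_1\otimes\Bbbk$ injects into the kernel in (2). Hence $\#(\Gamma_N/p)\le p^t$. If $p=2$, then $V_N$ contains the group generated by $-1$ and $\alpha$, which has order $2^{N+1}$. So $\#\Gamma_N\ge p^{Nt}$ for every $p$, and (3) follows.
\end{proof}

\subsection{Patching}
Call an irreducible component of $\Spec R_1$ \emph{good} if it has dimension $2d+1$ and lies in $\Supp\cM$.

\begin{proposition}\label{prop:patch}
Let $\q$ be a nice prime with $\dim\cM_\q\ge2d$. Then every irreducible component of $\Spec R_1$ through $\q$ is good.
\end{proposition}

\begin{proof}
An unramified extension of $E$ changes neither the hypothesis nor the conclusion, so we may use $\rho_\q$ and the sets $Q_N$.

\emph{Step 1: the rings.}
Put $\Sigma'=\Sigma\cup\Sigma_\infty$. Consider the ring classifying the lifts $\varrho$ of $\rhobar$ on $G_{F,\Sigma\cup Q}$ which satisfy the local conditions of Section~\ref{sec:rings}, together with matrices $\beta_v\equiv1$ for $v\in\Sigma'$. The lifts $\beta_v\varrho|_{G_v}\beta_v^{-1}$ make it an $R_\zeta^\loc$-algebra. Adjoin a formal variable $T$, and complete at the kernel of the surjection onto $\F[[T]]$ defined by $\rho_\q$ and $\beta_v=1$. Call the result $A'_{\zeta,Q}$. Let $A_{\zeta,Q}$ be its quotient on which $\det\varrho=\varepsilon^{-1}$, and define $A_\zeta^\loc$ from $R_\zeta^\loc[[T]]$ by the same completion. These rings have residue field $\Bbbk$. They are algebras over the completion $\mathcal W$ of $\cO[[T]]_{(\varpi)}$.

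A lifting ring is a completion of an algebra of finite type over the pseudo-deformation ring, whose spectrum is a $\PGL_2$-torsor over the absolutely irreducible locus \cite{Che14,WE18}. Hence $A_{\zeta,Q}\otimes_{R_{\zeta,Q}}R_\zeta=A_\zeta$. Moreover $(R_{\zeta,Q})_\q\to A_{\zeta,Q}$ is flat, with closed fibre of dimension $e=3+4|\Sigma'|+1$.

The tangent space of $A'_{\zeta,Q_N}$ over $A^\loc_\zeta$ consists of the cocycles in $\ad$ together with trivializations at the places of $\Sigma'$. Its dimension is $g=h+3+\sum_{v\in\Sigma'}h^0(G_v,\ad)$, where $h$ is the dimension of the space of classes trivial at $\Sigma'$. The Greenberg--Wiles formula holds over $\Bbbk$, by passage to the limit from finite coefficients. We have $h^0(G_F,\ad)=1$ and $h^0(G_F,\ad(1))=\epsilon$, the dual Selmer group has dimension $2\epsilon$, and each place of $Q_N$ contributes $2$. So $g=2r+4+\epsilon$.

Put $B_\zeta=A_\zeta^\loc[[y_1,\dots,y_g]]$. Choose surjections $B_\zeta\to A'_{\zeta,Q_N}$ which agree modulo $\varpi$ for the two values of $\zeta$. By Lemma~\ref{lem:local},
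\begin{equation}\label{eq:dimB}
\dim B_\zeta=1+5d+3|\Sigma_p|+4|S|+g=2d+e+r+t .
\end{equation}

\emph{Step 2: the modules.}
Twisting by the tautological character of $\Gamma_N$ gives a map $A'_{\zeta,Q_N}\to A_{\zeta,Q_N}[\Gamma_N]$. Through this map $B_\zeta$ acts on
\[
\sM_{\zeta,N}=\cM_{\zeta,Q_N}\otimes_{R_{\zeta,Q_N}}A_{\zeta,Q_N}[\Gamma_N].
\]
Put also $\sM=(\cM\otimes_{R_1}A_1)^{\oplus2^r}$. Let $1+u_1,\dots,1+u_{r+t}$ act through the $\delta_v$, $v\in Q_N$, and through a basis of $\Gamma_N$. Lift this basis to elements $\gamma_j\in G_F$. Let $x_1,\dots,x_{r+t}\in\m_{B_\zeta}$, which depend on $N$, be lifts of the elements $\tr\varrho(\tau_v)-2$ and $(\varepsilon\det\varrho)(\gamma_j)-1$. They act as $u_i^2/(1+u_i)$ and $(1+u_i)^2-1$ respectively. We have the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\sM_{\zeta,N}/\varpi$ does not depend on $\zeta$.
\item $\sM_{\zeta,N}$ is flat over $\cO[\Delta_{Q_N}\times\Gamma_N]$, and $\sM_{\zeta,N}/(\varpi,u)\simeq\sM/\varpi$.
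\item The $B_1$-module $\sM_{1,N}/(x)$ has a filtration with at most $2^{r+t}$ steps, whose graded pieces are quotients of $\sM$.
\end{enumerate}
Property (a) is clear, and (b) follows from Lemma~\ref{lem:modules}(1),(2). For (c), killing the last $t$ elements $x_i$ replaces $\cO[\Gamma_N]$ by $\cO[\Gamma_N/2]$. This ring is filtered by at most $2^t$ characters of order at most $2$. By Lemma~\ref{lem:modules}(3), each resulting piece is isomorphic to the untwisted module $\cM_{1,Q_N}\otimes A_{1,Q_N}$. Modulo $u_1^2,\dots,u_r^2$, this module is filtered by $2^r$ copies of $\sM$.

\emph{Step 3: the limit.}
Fix generators $z_i$ of the maximal ideal of $A_1/\varpi$, and lift them to $B_\zeta$ for each $N$. On $\sM_{\zeta,N}$ we have
\[
(\varpi,z,u)^{r+t+1}\sM_{\zeta,N}\subset\m_{B_\zeta}\sM_{\zeta,N}\subset(\varpi,z,u)\sM_{\zeta,N},
\]
by (b) and because $u_i^2$ acts through $(\varpi,x_i)$. The number of generators over $B_\zeta$ is therefore bounded, and
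\[
\sM_{\zeta,\infty}=\varprojlim_k\prod\nolimits_{\mathcal U}\sM_{\zeta,N}/\m_{B_\zeta}^k
\]
is a finite $B_\zeta^\natural$-module.

By (b), a fixed minimal free resolution of $\sM/\varpi$ over $\Bbbk[[z]]$ lifts to a free resolution of $\sM_{\zeta,N}$ over $\mathcal W[[z]][\Delta_{Q_N}\times\Gamma_N]$. The limit of these resolutions is a finite free complex over $\mathcal W^\natural[[z,u]]$ with $H_0=\sM_{\zeta,\infty}$. Modulo $(\varpi,u)$ it is a flat base change of the fixed resolution, so it has no higher homology. Hence $(\varpi,u)$ is a regular sequence on $\sM_{\zeta,\infty}$, and
\[
\dim\sM_{\zeta,\infty}=\dim(\sM/\varpi)+1+r+t=\dim\cM_\q+e+r+t .
\]
Comparison with \eqref{eq:dimB} shows that $\dim\cM_\q=2d$ and $\dim\sM_{\zeta,\infty}=\dim B_\zeta^\natural$.

\emph{Step 4: supports.}
By Lemma~\ref{lem:local}(1), $\sM_{\zeta_0,\infty}$ has full support. By (a), the support of $\sM_{1,\infty}$ contains $\Spec B_1^\natural/\varpi$. Every minimal prime of $B_1^\natural$ lies in a prime minimal over $\varpi$, and $\varpi$ is a nonzerodivisor on $\sM_{1,\infty}$. So Lemma~\ref{lem:local}(2) shows that $\sM_{1,\infty}$ has full support.

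The surjections $B_1\to A'_{1,Q_N}\to A_1$ have as their limit a surjection $B_1^\natural\to A_1^\natural$, which kills the limits of the $x_i$. Since the bound in (c) does not depend on $N$, we get
\[
V(x)=\Supp\sM_{1,\infty}/(x)\subset\Supp(\sM\otimes_{A_1}A_1^\natural)\subset\Spec A_1^\natural\subset V(x).
\]
So all these sets are equal. As $B_1^\natural$ is equidimensional, their components have dimension at least $\dim B_1-r-t=2d+e$. The map $(R_1)_\q\to A_1^\natural$ is faithfully flat with closed fibre of dimension $e$. Hence $\cM_\q$ has full support, and each component of $\Spec(R_1)_\q$ has dimension at least $2d$. Equality holds because $\dim\cM_\q=2d$.
\end{proof}

\subsection{Pro-modularity}

\begin{theorem}\label{thm:promod}
Assume that $M_\m\ne0$. Let $\mathfrak p$ be a maximal ideal of $R_1[1/p]$ whose representation $\rho_{\mathfrak p}$ is absolutely irreducible. Then every irreducible component of $\Spec R_1$ through $\mathfrak p$ is good.
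\end{theorem}

\begin{proof}
By Lemma~\ref{lem:modules}(1), $\Supp\cM$ has a component of dimension at least $2d+1$. It contains a nice prime by Lemma~\ref{lem:nice}, and Proposition~\ref{prop:patch} applies at this prime. So some component of $\Spec\bar R$ lies in a good component.

Let $Z_1$ be the union of the components of $\Spec\bar R$ with this property, and $Z_2$ the union of the others. Suppose that $Z_2\ne\emptyset$. By Proposition~\ref{prop:conn} and (H1), $\dim(Z_1\cap Z_2)>d+|S|$. So $Z_1\cap Z_2$ contains a nice prime. All components of $\Spec R_1$ through it are good by Proposition~\ref{prop:patch}, which contradicts the definition of $Z_2$. Hence Proposition~\ref{prop:patch} applies at every nice prime.

The completion of $R$ at $\mathfrak p$ is the fixed-determinant deformation ring of $\rho_{\mathfrak p}$, and $(h^1-h^2)(G_{F,\Sigma},\ad^0\rho_{\mathfrak p})=2d$. So each component of $\Spec R_1$ through $\mathfrak p$ has dimension at least $2d+1-|S|$. By Lemma~\ref{lem:nice} it contains a nice prime, and it is therefore good.
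\end{proof}

%======================================================================
\section{Classicality and the proof of Theorem~\ref{thm:A}}\label{sec:class}

\subsection{Transfer to Hilbert modular varieties}\label{sec:transfer}
Let $\widetilde H^d(U^p,E)$ be the completed cohomology in degree $d$ of the Shimura varieties for $\mathrm{Res}_{F/\Q}\GL_2$, of neat tame level $U^p$. We say that a representation of $G_F$ \emph{occurs} if, for some $U^p$ and $E$, its system of spherical Hecke eigenvalues has a nonzero eigenspace in $\widetilde H^d(U^p,E)$.

\begin{proposition}\label{prop:hilbert}
In the situation of Theorem~\ref{thm:promod}, the representation $\rho_{\mathfrak p}$ occurs.
\end{proposition}

\begin{proof}
Put $K_n=K^{p^n}$ and $a_n=[K:K_n]$. Consider the complex manifolds
\[
Y_n=\PGL_2(F)\backslash(\mathbb C\smallsetminus\mathbb R)^d\times\PGL_2(\mathbb A_F^\infty)/UK_n
\]
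and the finitely generated $\Lambda$-modules $\widetilde H_j=\varprojlim_nH_j(Y_n,\cO)$. Intersection numbers define a sesquilinear pairing
\[
\widetilde H_d\times\widetilde H_d\to\Lambda,\qquad\langle z,z'\rangle=\varprojlim_n\sum_{g\in K/K_n}(z_n\cdot gz'_n)\,g ,
\]
for which the $T_v$ are self-adjoint. Let $N$ be the quotient of $\widetilde H_d$ by the kernel of this pairing. Pairing with a set of generators embeds $N$ in some $\Lambda^m$.

\emph{Step 1: $\T$ acts on $N$, and $N_\m$ is classical.}
The matrix coefficients of $\langle z,z'\rangle$ on $W_k$ are intersection numbers of classes in $H_d(Y_0,W_k)$. So the image of $N[1/p]$ in $\End(W_k)^m$ is a Hecke subquotient of a sum of copies of the interior cohomology $H^d_!(Y_0,W_k)$. Interior cohomology is semisimple, contains the cuspidal cohomology, and otherwise involves only one-dimensional automorphic representations \cite{Hrd87}. By the Jacquet--Langlands correspondence, all its eigensystems are classical points of $\T$ of the same weight. This gives the claim, since $N$ is compact. For the same reason $\T$ acts continuously on each $H^d_!(Y_n,E)$.

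\emph{Step 2: the action is faithful.}
We use the following theorem of Harris (see \cite[\S2]{CE09}). For a finitely generated $\Lambda$-module $L$,
\[
\dim L_{K_n}[1/p]=a_n\,\mathrm{rank}_\Lambda L+o(a_n),\qquad\dim H_i(K_n,L)[1/p]=o(a_n)\quad(i\ge1).
\]
Let $0\ne t\in\T$. As $M$ is free, $M/tM$ has smaller rank than $M$. So the rank of $t$ on $M_{K_n}[1/p]$ is at least a positive multiple of $a_n$ for large $n$. The one-dimensional representations contribute a space of bounded dimension. By Jacquet--Langlands, the rank of $t$ on $H^d_!(Y_n,E)$ is also at least a positive multiple of $a_n$. This is the rank of the bilinear form $(tz\cdot z')$ on $H_d(Y_n,E)$.

By the spectral sequence $H_i(K_n,\widetilde H_j)\Rightarrow H_{i+j}(Y_n,\cO)$, the image of $\widetilde H_d[1/p]$ in $H_d(Y_n,E)$ has codimension $o(a_n)$. For large $n$ the form is therefore nonzero on this image. Hence $tN\ne0$.

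\emph{Step 3: the eigenvector.}
Let $\mathfrak P\subset\mathfrak p$ be a minimal prime of $R_1$. By Theorem~\ref{thm:promod}, it defines a minimal prime of $\T_\m$, and $\dim R_1/\mathfrak P=2d+1$. Choose $0\ne t\in\T_\m$ with $\mathfrak Pt=0$. Then $tN$ is a nonzero classical module killed by $\mathfrak P$. By Proposition~\ref{prop:finite}, $(tN)_H$ is finite over $R_1/\mathfrak P$ and has full support. In particular its fibre at $\mathfrak p$ is nonzero. Since $tN$ is a quotient of $\widetilde H_d$, we obtain an eigenvector for $\mathfrak p$ in $\Hom_{\mathrm{cont}}(\widetilde H_d,E)$. This space is the completed cohomology of the tower $(Y_n)$.

Finally, the tower for $\GL_2$ is a torsor over this one, under the compact $p$-adic Lie group $\mathcal Z=(\mathbb A_F^\infty)^\times/\overline{F^\times\prod_{v\nmid p}\cO_{F_v}^\times}$. The determinant maps that tower to $\mathcal Z$, equivariantly for $z\mapsto z^2$. So, for a torsion-free open subgroup $\mathcal Z_0$, the tower is a trivial $\mathcal Z_0$-torsor over its quotient by $\mathcal Z_0$. This quotient is a finite covering of $(Y_n)$. Hence pull-back is injective on completed cohomology with coefficients in $E$. The same is true of the passage to a neat tame level.
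\end{proof}

\subsection{Classicality}
We use the following result, which makes no assumption on $p$, on $F$ or on $\rhobar$.

\begin{theorem}[{Jiang \cite[Theorem~1.1]{Jia26b}; see \cite{Jia26a} for parallel weights}]\label{thm:jiang}
Let $\rho:G_F\to\GL_2(E)$ be continuous, unramified at almost all places, absolutely irreducible, and de Rham with regular Hodge--Tate weights. If $\rho$ occurs, then it is the representation attached to a Hilbert modular eigenform.
\end{theorem}

Neither the hypotheses on $\rho$ nor the conclusion are affected by duality or Tate twists, so the normalization of the Eichler--Shimura relation does not matter. We also need a standard fact (compare \cite[Lemma~4.4]{Die26}).

\begin{lemma}\label{lem:irr}
Condition \textup{(G)} is preserved by restriction to a finite totally real extension $F'/F$.
\end{lemma}

\begin{proof}
Only irreducibility is in question, and we may assume that $F'/F$ is Galois. If it fails, Clifford's theorem shows that $\rho|_{G_{F'}}$ is a sum of two conjugate characters. A de Rham character of a totally real field is a power of $\varepsilon$ times a character of finite order. So the two characters have the same Hodge--Tate weights, which contradicts (G).
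\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
By Lemma~\ref{lem:irr} and solvable base change and descent \cite[Lemma~2.2.2]{BLGGT14}, we may replace $F$ by the top of any finite tower of totally real cyclic extensions. We do so several times.

First we reduce to the case where $\rhobar$ is modular. Suppose that $\rhobar=\bar\chi_1\oplus\bar\chi_2$. If $p$ is odd, $\bar\chi$ cuts out a cyclic CM extension $L$ of $F$, and we replace $F$ by the maximal totally real subfield of $L$. If $p=2$, the $\bar\chi_i$ have odd order, so we may assume that they are trivial; we then let $L/F$ be any CM quadratic extension. In both cases $\rhobar$ is the semisimplification of $\Ind_{G_L}^{G_F}(\bar\chi_1|_{G_L})$. Choose an algebraic Hecke character of $L$ whose infinity type is a CM type. Multiply it by a character of finite order so that it reduces to $\bar\chi_1|_{G_L}$. Its automorphic induction $\pi$ is regular algebraic and cuspidal, and $\bar r_\pi\simeq\rhobar$.

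So let $\pi$ be given with $\bar r_\pi\simeq\rhobar$. If $p=2$ and $\rhobar$ becomes reducible in some tower of the above kind, we arrange that it is trivial. The characters $\varepsilon\det\rho$ and $\varepsilon\det r_\pi$ are totally even. Each is the product of a totally even character of finite order and a character of the cyclotomic $\Z_p$-extension. After base change the finite order factors are trivial. Taking square roots, we find residually trivial characters $\theta,\theta'$, unramified outside $p$, such that $\rho\otimes\theta$ and $r_\pi\otimes\theta'$ have determinant $\varepsilon^{-1}$.

By \cite[Lemma~4.1.2]{CHT08}, we may further assume that there is a set $S$ as in Section~\ref{sec:rings} such that $\rho$ and $r_\pi$ are unramified outside $\Sigma_p\cup S$ and unipotently ramified at $S$. Finally, we take successive totally real quadratic extensions in which all places of $S$ are inert. Each one doubles $d$ and leaves $|S|$ unchanged. So we may assume (H1) and (H2).

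The Jacquet--Langlands transfer of $\pi$ gives a continuous $p$-adic eigenform on $D^\times\backslash(D\otimes\mathbb A_F^\infty)^\times$ of tame level $U$. Its product with $\theta'\circ\mathrm{Nrd}$ has trivial central character, so $M_\m\ne0$. The representation $\rho\otimes\theta$ defines a maximal ideal of $R_1[1/p]$, and it occurs by Proposition~\ref{prop:hilbert}. Multiplying an eigenvector by the function $\theta^{-1}\circ\det$ on the set of connected components shows that $\rho$ occurs. By Theorem~\ref{thm:jiang}, $\rho$ is modular. \qed

%======================================================================
\section{Two applications of Theorem~\ref{thm:A}}\label{sec:app}

\subsection{Proof of Theorem~\ref{thm:B}}
The representations $\rho_{A,\lambda}$ satisfy (G). This is well known, and the proofs recalled in \cite[Lemmas~6.1 and~6.2]{Die26} apply to every totally real $F$ and every $\lambda$. By Theorem~\ref{thm:A}, $\rho_{A,\lambda}$ is modular for the given $\lambda$. Comparing Frobenius traces shows that it is modular for all $\lambda$. \qed

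\subsection{Proof of Theorem~\ref{thm:C}}
We use Taylor's method \cite{Tay02}, with a reducible auxiliary representation. Let $\rhobar$ be defined over the finite field $k$. After a totally real extension, we may assume that $\det\rhobar=\bar\varepsilon$. Choose a totally real field $L$ with $\cO_L/p\simeq k$, and an odd prime $\ell\ne p$ unramified in $L$.

Consider abelian varieties $A$ of dimension $[L:\Q]$ with real multiplication by $\cO_L$, polarized by the inverse different, together with symplectic isomorphisms
\[
A[p]\simeq\rhobar,\qquad A[\ell]\simeq\cO_L\otimes(\Z/\ell\oplus\mu_\ell).
\]
Their moduli space is a smooth, geometrically connected variety \cite{Rap78,Tay02}. It has a point at each real place, of the form $\mathcal E\otimes\cO_L$ for a real elliptic curve $\mathcal E$. Indeed, in odd characteristic all involutions of determinant $-1$ are conjugate under $\SL_2$. For $p=2$ the nontrivial involutions form one class in $\SL_2(k)$, and we choose the sign of the discriminant of $\mathcal E$ according to whether complex conjugation acts trivially on $\rhobar$.

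By the theorem of Moret-Bailly \cite{MB89}, there is a point $A$ over a totally real field $F'$. We enlarge $F'$ so that it is Galois over the original field $F$. Theorem~\ref{thm:B}, applied at a prime above $\ell$, shows that $A$ is modular over $F'$. So the reduction of $\rho|_{G_{F'}}$ is modular. By Lemma~\ref{lem:irr} and Theorem~\ref{thm:A}, $\rho|_{G_{F'}}$ is modular. \qed

%======================================================================
\begin{thebibliography}{BLGGT14}

\bibitem[BLGGT14]{BLGGT14} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[B\"oc07]{Boc07} G. B\"ockle, \emph{Presentations of universal deformation rings}, LMS Lecture Note Ser. 320 (2007).
\bibitem[BIP23]{BIP23} G. B\"ockle, A. Iyengar, V. Pa\v sk\=unas, \emph{On local Galois deformation rings}, Forum Math. Pi 11 (2023).
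\bibitem[CE09]{CE09} F. Calegari, M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).
\bibitem[Car94]{Car94} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[Che14]{Che14} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[CHT08]{CHT08} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Die26]{Die26} L. Dieulefait, \emph{Some instances of modularity for residually reducible representations in the mixed case}, arXiv:2611.04017.
\bibitem[Don92]{Don92} S. Donkin, \emph{Invariants of several matrices}, Invent. Math. 110 (1992).
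\bibitem[DPS25]{DPS25} G. Dospinescu, V. Pa\v sk\=unas, B. Schraen, \emph{Infinitesimal characters in arithmetic families of Galois representations}, Selecta Math. (2025).
\bibitem[DLLM26]{DLLM26} A. Dotto, D. Le, B. V. Le Hung, S. Morra, \emph{A note on finite length for $\GL_2$}, arXiv:2611.20896.
\bibitem[DT26]{DT26} A. Dotto, J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank $2$}, arXiv:2610.41764.
\bibitem[HL15]{HL15} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Hrd87]{Hrd87} G. Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$}, Invent. Math. 89 (1987).
\bibitem[Hts62]{Hts62} R. Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. 84 (1962).
\bibitem[Jan03]{Jan03} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
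\bibitem[Jia26a]{Jia26a} Y. Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426.
\bibitem[Jia26b]{Jia26b} Y. Jiang, \emph{Fontaine operators and Vinberg semigroups}, arXiv:2611.35340.
\bibitem[KW09]{KW09} C. Khare, J.-P. Wintenberger, \emph{Serre's modularity conjecture (II)}, Invent. Math. 178 (2009).
\bibitem[LBC]{LBC} \emph{Langlands base change for Hilbert modular forms over five real quadratic fields}, arXiv:2612.48876.
\bibitem[MB89]{MB89} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'ENS 22 (1989).
\bibitem[OAI26]{OAI26} OpenAI, \emph{Fontaine--Mazur modularity at the prime $2$}, preprint (2026), github.com/openai/math.
\bibitem[Pan22]{Pan22} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[PQ25]{PQ25} V. Pa\v sk\=unas, J. Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, arXiv:2505.03544.
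\bibitem[Rap78]{Rap78} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).
\bibitem[ST03]{ST03} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem[Sch18]{Sch18} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem[Ski09]{Ski09} C. Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
\bibitem[SW99]{SW99} C. Skinner, A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[Sor26]{Sor26} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.
\bibitem[Tay02]{Tay02} R. Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu 1 (2002).
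\bibitem[Tay08]{Tay08} R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Tho26]{Tho26} J. Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL(2)$}, arXiv:2608.07186.
\bibitem[VdB91]{VdB91} M. Van den Bergh, \emph{Cohen--Macaulayness of modules of covariants}, Invent. Math. 106 (1991).
\bibitem[WE18]{WE18} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).
\bibitem[WE20]{WE20} C. Wang-Erickson, \emph{Deformations of residually reducible Galois representations via $A_\infty$-algebras}, preprint.
\bibitem[Zha25]{Zha25} X. Zhang, \emph{On the Fontaine--Mazur conjecture for $p=3$}, arXiv:2412.06812.
\bibitem[ZH26]{ZH26} J. Zhao, Y. Hu, \emph{Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations}, arXiv:2611.04350.

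\end{thebibliography}

\end{document}
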